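\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\begin{document}
\title{Perturbative renormalization of lattice QCD with rooted staggered quarks by flow equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Staggered quarks, combined with a fourth root of the quark determinant, underlie a large part of numerical QCD. Their use presupposes that the lattice theory is renormalizable and has the right continuum limit. This has remained an assumption even in perturbation theory.

We prove it to all orders of the loop expansion, for $SU(N_c)$ gauge theory on the infinite four-dimensional lattice and for a class of actions which includes smeared and improved ones. The renormalization is multiplicative and mass independent. The correlation functions of gluons, quarks and quark bilinears converge at the rate $a^2$, up to logarithms. Their limit is invariant under the Euclidean group and under $U(4)$ taste rotations. After the fourth root is taken, it coincides with the continuum limit of Wilson's lattice QCD with one quark for each staggered field.
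\end{abstract}

\section{Introduction}

A lattice regularization of Quantum Chromodynamics keeps gauge invariance exact, but it forces a compromise on the quarks. Wilson's action describes one quark per field and breaks chiral symmetry. The staggered action \cite{Sus,STW,KS} keeps a chiral symmetry and is cheap to simulate, but its massless propagator has sixteen poles in the Brillouin zone. These are interpreted as the components of four Dirac fermions, called tastes. At lattice spacing $a>0$ only a discrete part of the taste symmetry survives, and it is tied to the lattice rotations and translations. In simulations the unwanted tastes are removed by taking the fourth root of the quark determinant \cite{MPR}. The resulting theory is nonlocal for $a>0$ \cite{BGS}.

The first question to ask about such a regularization is whether it reproduces QCD in perturbation theory. One has to show that the parameters of the gauge invariant action absorb all divergences, that the broken symmetries return as $a\to0$, and that the limit agrees with that of an accepted regularization.

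For Wilson quarks, renormalizability to all orders was proved by Reisz \cite{R2} on the basis of his lattice power counting theorem \cite{R1}. Reisz and Rothe \cite{RR} extended the proof to Ginsparg--Wilson quarks. As L\"uscher pointed out \cite{Lue}, the additional poles put staggered quarks outside the hypotheses of this theorem. Golterman and Smit \cite{GS} determined the counterterms allowed by the staggered symmetries and computed the one-loop self-energy. Symmetry also excludes lattice corrections of dimension five, so that cutoff effects of order $a^2$ are expected \cite{Luo,LS}. Giedt \cite{Gie} proved a power counting theorem for staggered Feynman integrals. It covers integrals all of whose degrees of divergence are negative, and he left renormalizability as an open problem. To our knowledge this is the strongest all-order result so far. The perturbative justification of the fourth root \cite{BG,Sha} and Shamir's renormalization group argument \cite{Shamir} both take the renormalizability of the unrooted theory as an assumption.

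The flow equations of the renormalization group give inductive proofs of renormalizability which avoid the analysis of overlapping divergences \cite{Pol,KKS}. They have been applied to continuum Yang--Mills theory \cite{Cos,FHH,EGK}, where all counterterms permitted by power counting are available. On the lattice, Pernici \cite{Per} used them for scalar and Yukawa models, including a simple kind of staggered fermion without gauge fields. Borji and Kopper \cite{BK} gave a rigorous treatment of lattice $\phi^4_4$ theory. To prove that rotation invariance is restored, they subtract the flow equations of two lattice theories. The difference is driven by the difference of the propagators and by its boundary values, and it gains a power of the lattice spacing.

In the present work we use this idea to compare staggered and Wilson quarks with a common continuum flow. We prove, to all loop orders, that staggered QCD is multiplicatively renormalizable, that its cutoff effects are $O(a^2)$ up to logarithms, that Euclidean and taste symmetry are restored, and that the rooted theory has the same limit as Wilson's theory. The volume is infinite and the gluons are massless. We do not use the results of \cite{R1,R2,Gie}. All statements concern formal power series in the coupling.

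Three difficulties arise which are absent from \cite{BK}. First, the two lattice theories have different fields, and the staggered one conserves momentum only modulo $\pi/a$. We centre the infrared cutoff on all sixteen poles and start the flow at a small fraction of $1/a$. Below that scale both theories obey flow equations for the same continuum fields, with exact momentum conservation. Second, a gauge invariant action has fewer parameters than there are relevant terms, so that most boundary values cannot be prescribed. We show that the Slavnov--Taylor identity at one fixed scale forces them to converge. Third, the infrared cutoff has to be removed, uniformly in $a$, without a gluon mass counterterm. The same identity makes this possible.

Section \ref{S2} defines the theories and derives the flow equations and the Slavnov--Taylor identity. Section \ref{S3} proves renormalizability and the universality of the limit in the presence of the infrared cutoff (Theorem \ref{T1}). Section \ref{S4} proves the restoration of $O(4)$ and taste symmetry (Theorem \ref{T2}). In section \ref{S5} we remove the infrared cutoff (Theorem \ref{T3}) and take the fourth root (Theorem \ref{T4}).

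\section{The flow equations}\label{S2}

\subsection{Gluons and quarks on the lattice}

We choose units in which the renormalization scale is $1$ and work on $a\mathbb Z^4$, $0<a\le\frac12$. The gauge group is $SU(N_c)$, $N_c\ge2$. We write $\langle f,g\rangle=a^4\sum_xf(x)\cdot g(x)$, where the dot sums over components and equals $-2\tr$ on $su(N_c)$. The forward difference $\nabla$ maps site fields to link fields. In Fourier transforms a link field is placed at the midpoint of its link.

The gauge action $S_g(U)$ is the sum of the translates of an $a$-independent, gauge invariant function of finitely many links, smooth near $U=1$. It is invariant under the hypercubic group, reflections included. Let $\frac12\langle A,MA\rangle$ be the quadratic part of $S_g(e^{aA})$. Gauge invariance gives $M\nabla=0$. We assume that the symbol of $M+\nabla\nabla^T$ is invertible for $p\notin\frac{2\pi}a\mathbb Z^4$ and equals $p^2\delta_{\mu\nu}+O(a^2|p|^4)$.

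The quark fields $\chi,\bar\chi$ are in the fundamental representation. They carry a flavour index $f=1,\dots,N_f$, with masses $m=(m_f)$, and there are $n_r$ identical replicas of each flavour. Until section \ref{root}, $n_r$ is a positive integer. Let $\gamma_\mu$ be Hermitian Dirac matrices, and for $O\in O(4)$ let $\Omega_O$ be a unitary matrix with $\Omega_O^\dagger\gamma_\mu\Omega_O=\sum_\nu O_{\mu\nu}\gamma_\nu$.

\medskip\noindent\emph{Staggered quarks.} Here $\chi$ has no spin index. Put
\[
\Gamma(x)=\gamma_1^{x_1/a}\cdots\gamma_4^{x_4/a},\qquad \Psi=\Gamma\chi,\qquad\bar\Psi=\bar\chi\,\Gamma^\dagger .
\]
The staggered signs $\eta_\mu$ are defined by $\gamma_\mu\Gamma(x)=\eta_\mu(x)\Gamma(x+ae_\mu)$. Consider the transformations
\begin{align}
\Psi(x)&\to\Omega_O\Psi(O^{-1}x)\Omega_O^\dagger, &\bar\Psi(x)&\to\Omega_O\bar\Psi(O^{-1}x)\Omega_O^\dagger,\label{rot}\\
\Psi(x)&\to\Psi(x+ae_\mu)\gamma_\mu, &\bar\Psi(x)&\to\gamma_\mu\bar\Psi(x+ae_\mu),\label{shift}\\
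\Psi_f&\to i\gamma_5\Psi_f\gamma_5, &\bar\Psi_f&\to i\gamma_5\bar\Psi_f\gamma_5,\qquad m_f\to-m_f.\label{flip}
\end{align}
In (\ref{rot}) $O$ is hypercubic, and (\ref{flip}) acts on one flavour. The links are moved by the underlying isometry. These maps preserve the form $\Psi=\Gamma\chi$, because $\Omega_O\Gamma(O^{-1}x)\Omega_O^\dagger$, $\Gamma(x+ae_\mu)\gamma_\mu$ and $\gamma_5\Gamma(x)\gamma_5$ all equal $\pm\Gamma(x)$. On $\chi$ each of them is thus a lattice isometry followed by a $2a$-periodic phase. They are the usual staggered symmetries \cite{GS}.

We admit any gauge covariant Dirac operator $D(U)$ with the following properties. The operator $aD(U)$ is independent of $a$, of finite range in the sites and links, and smooth near $U=1$. The form $\langle\bar\chi,D(U)\chi\rangle$ is invariant under (\ref{rot})--(\ref{flip}). Finally
\[
D(1)\chi(x)=\frac1{2a}\sum_\mu\sum_{j>0\ \rm odd}h_j\,\eta_\mu(x)\,[\chi(x+jae_\mu)-\chi(x-jae_\mu)],
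\]
where the real function $h(t)=\sum_jh_j\sin jt$ has $h'(0)=1$ and vanishes only on $\pi\mathbb Z$. This covers the one-link action, as well as stout smeared, asqtad and HISQ actions \cite{HISQ} with coefficients independent of coupling and mass.

\medskip\noindent\emph{Wilson quarks.} For comparison we use four tastes of Wilson quarks. Now $\Psi=\chi$ and $\bar\Psi=\bar\chi$ are unconstrained $4\times4$ matrices, paired by the trace. The Wilson--Dirac operator $D(U)$ acts on the left index of $\Psi$, and the right index is the taste. The action is invariant under (\ref{rot}), (\ref{shift}) and
\begin{equation}\label{taste}
\Psi_f\to\Psi_fu_f,\qquad\bar\Psi_f\to u_f^\dagger\bar\Psi_f,\qquad u_f\in U(4).
\end{equation}

A \emph{regularization} is a choice of $S_g$ and $D$ as above. We set
\[
\kappa=2\ \text{ for staggered quarks},\qquad\kappa=1\ \text{ for Wilson quarks}.
\]
Let $\cG_0$ be the group generated by global colour rotations, $U(n_r)$ replica rotations, the phases of the single flavours, (\ref{rot}) and (\ref{shift}). Let $\cG$ be $\cG_0$ enlarged by (\ref{flip}) for staggered quarks and by (\ref{taste}) for Wilson quarks.

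Quark bilinears are generated by a smooth source $\Theta$ on $\mathbb R^4$. It takes values in the space $\mathcal E$ of linear maps of spin $\otimes$ taste $\otimes$ flavour. For Wilson quarks the source term is $B(\Theta)=a^4\sum_x\tr\bar\Psi\Theta\Psi$. For staggered quarks we use symmetric point-split operators as in \cite{Gol},
\begin{equation}\label{bil}
B(\Theta)=a^4\sum_x\sum_{v\in\{-1,0,1\}^4}2^{-2-\sum_\mu|v_\mu|}\tr\big[\bar\Psi(x)\,\Theta(x+\tfrac a2v)\,U(x,x+av)\,\Psi(x+av)\big].
\end{equation}
Here $U(x,y)$ is the average of the parallel transporters along the shortest paths. We let $\cG$ act on $\Theta$ by the substitutions which leave $\int\tr\bar\Psi\Theta\Psi$ invariant. Then $B$ is invariant as well.

\subsection{The bare action}

Let $U=\exp(aZ_AA)$ and let $c$ be the ghost field. The BRST transformation is the odd derivation of the fields $\Phi=(A,c,\chi,\bar\chi)$ given by
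\begin{gather*}
sU_\mu(x)=Z_c\,[U_\mu(x)c(x+ae_\mu)-c(x)U_\mu(x)],\\
sc=-Z_cc^2,\qquad s\chi=-Z_cc\chi,\qquad s\bar\chi=-Z_c\bar\chi c .
\end{gather*}
It satisfies $s^2=0$. Each field has an antifield $\Phi^*$ of opposite statistics, which transforms contragrediently under $\cG$. Dimensions and ghost numbers are as follows. The last line is needed only for scales below $1$.
\[
\begin{array}{l|ccccccc}
&A&c&\chi,\bar\chi&A^*&c^*&\chi^*,\bar\chi^*&\Theta\\\hline
\text{dimension }d&1&1&3/2&2&2&3/2&1\\
\text{ghost number}&0&1&0&-1&-2&-1&0\\
\text{infrared dimension }d'&1&1&2&2&2&1&
\end{array}
\]
With $j$ the density of Haar measure in exponential coordinates, the bare action is
\begin{equation}\label{bare}
\begin{split}
S={}&Z_gS_g(U)+\sum_f\Big\langle\bar\chi_f,\Big(Z_fD(U)+m^c_f+\sum_{f'}Z_{ff'}m_{f'}\Big)\chi_f\Big\rangle+B(Z_\Theta\Theta)+\mathcal C(\Theta,m)\\
&+\langle\Phi^*,s\Phi\rangle-\hbar\sum_{x,\mu}\log j(aZ_AA_\mu(x)).
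\end{split}
\end{equation}
The weight is $e^{-S/\hbar}$, so that $\hbar$ is the square of the renormalized coupling. The constant $Z_\Theta$ is a linear map of $\mathcal E$. The contact term $\mathcal C$ is the integral over $\mathbb R^4$ of a polynomial of dimension at most four in $m$, $\Theta$ and its derivatives, and it vanishes for $\Theta=0$. It affects only products of bilinears at coinciding points.

All constants are formal power series in $\hbar$, independent of $m$. At order $\hbar^0$ each $Z$ is the identity and $m^c_f=\mathcal C=0$. We write $z^{(l)}$ for the list of their coefficients of order $\hbar^l$, made dimensionless with powers of $a$. Thus $m^c_f$ is multiplied by $a$, and the coefficient of a term of dimension $\omega$ in $\mathcal C$ by $a^{4-\omega}$. We split
\[
S=S_2+V,\qquad S_2=\tfrac12\langle A,MA\rangle+\langle\bar\chi,(D(1)+m)\chi\rangle+\langle A^*,\nabla c\rangle .
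\]

\subsection{The flow equation and the Slavnov--Taylor identity}

Fix a smooth radial function $\sigma$ with $\sigma(p)=1$ for $|p|\le1$ and $\sigma(p)=0$ for $|p|\ge2$. For $0<\Lambda\le\frac1{2a}$ let $\sigma_\Lambda$ be the Fourier multiplier obtained by periodizing $\sigma(p/\Lambda)$. The period is $\pi/a$ for staggered quarks and $2\pi/a$ for all other fields. Then $\sigma_\Lambda$ commutes with $M$, $\nabla$, $D(1)$ and $\cG$.

Put $G=(M+\nabla\nabla^T)^{-1}$, so that $G\nabla=\nabla(\nabla^T\nabla)^{-1}$. With $\partial_\Phi$ the left functional derivative, the propagators are encoded in
\[
\mathbf P^\Lambda=\tfrac12\langle\partial_A,(1-\sigma_\Lambda)G\,\partial_A\rangle+\langle\partial_{A^*},(1-\sigma_\Lambda)G\nabla\partial_c\rangle+\langle(1-\sigma_\Lambda)(D(1)+m)^{-1}\partial_{\bar\chi},\partial_\chi\rangle .
\]
For $|m_f|\le1/a$, including $m=0$, the cutoff removes all poles. The effective action $L^{a,\Lambda}=\sum_l\hbar^lL_l^{a,\Lambda}$ is defined, up to a constant which we drop, by
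\begin{equation}\label{eff}
e^{-L^{a,\Lambda}/\hbar}=e^{\hbar\mathbf P^\Lambda}e^{-V/\hbar}.
\end{equation}
These are the standard Feynman rules with gauge fixing term $\frac12\langle\nabla^TA,\nabla^TA\rangle$. Indeed the Faddeev--Popov term $\langle\nabla\bar c,sA\rangle$ arises from (\ref{bare}) by $A^*\to A^*+\nabla\bar c$, and the second term of $\mathbf P^\Lambda$ is the contraction of $c$ with $\nabla\bar c$.

All functionals are formal series in $\hbar$ and the fields. We derive the next identities on a periodic lattice with an even number of sites per direction, where there are finitely many variables. Order by order they relate finite sums of connected graphs. The lines of these graphs are periodizations of rapidly decreasing kernels, so the identities persist on the infinite lattice.

For a second order operator $\mathbf D$ and even functionals $X,Y$, let $(X,Y)_{\mathbf D}=\mathbf D(XY)-X\mathbf DY-Y\mathbf DX$. Differentiating (\ref{eff}) gives the flow equation
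\begin{equation}\label{FE}
\partial_\Lambda L=\hbar\dot{\mathbf P}L-\tfrac12(L,L)_{\dot{\mathbf P}},\qquad\dot{\mathbf P}=\partial_\Lambda\mathbf P^\Lambda .
\end{equation}

Gauge invariance is expressed by the Batalin--Vilkovisky master equation \cite{BV}, whose scale dependent form we take from Costello \cite{Cos}. Let
\[
\Delta=\langle\partial_\Phi,\partial_{\Phi^*}\rangle,\qquad\Delta_\Lambda=\langle\partial_\Phi,\sigma_\Lambda\partial_{\Phi^*}\rangle,\qquad Q=(S_2,\cdot)_\Delta .
\]
We have $\frac12(S,S)_\Delta=sS=-\hbar\,s\sum\log j$, and $\Delta S$ is the divergence of the vector field $s$. Its ghost and quark parts are divergence free, because the generators are traceless in both representations. Its link part preserves Haar measure. Hence $\frac12(S,S)_\Delta=\hbar\Delta S$, which means $\Delta e^{-S/\hbar}=0$. Since $\Delta S_2=(S_2,S_2)_\Delta=0$, this reads $(\hbar\Delta-Q)e^{-V/\hbar}=0$.

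The operator $Q$ is the linear vector field
\[
Q=\langle\nabla c,\partial_A\rangle+\langle MA,\partial_{A^*}\rangle-\langle\nabla^TA^*,\partial_{c^*}\rangle+\langle(D(1)+m)\chi,\partial_{\bar\chi^*}\rangle-\langle(D(1)+m)^T\bar\chi,\partial_{\chi^*}\rangle .
\]
The relations $MG+G\nabla\nabla^T=1$ and $\nabla^TG\nabla=1$ give $[\mathbf P^\Lambda,Q]=\Delta-\Delta_\Lambda$. Therefore $e^{\hbar\mathbf P^\Lambda}(\hbar\Delta-Q)=(\hbar\Delta_\Lambda-Q)e^{\hbar\mathbf P^\Lambda}$, and we obtain the Slavnov--Taylor identity $QL+\frac12(L,L)_{\Delta_\Lambda}=\hbar\Delta_\Lambda L$. At loop order $l\ge1$ it states
\begin{equation}\label{ST}
QL_l+(L_0,L_l)_{\Delta_\Lambda}=Y_l,\qquad Y_l:=\Delta_\Lambda L_{l-1}-\frac12\sum_{0<l'<l}(L_{l'},L_{l-l'})_{\Delta_\Lambda}.
\end{equation}
It holds for every choice of the constants in (\ref{bare}).

\subsection{Slowly varying fields}

We now evaluate $L$ on continuum fields $A,c,\psi,\bar\psi$ and their antifields, where $\psi,\bar\psi$ are $4\times4$ matrices. A map $\iota$ sends them to lattice fields. It evaluates $A,A^*$ at the midpoints of the links and the other fields at the sites. For staggered quarks it is instead
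\[
(\iota\psi)(x)=2\tr[\Gamma(x)^\dagger\psi(x)],\qquad(\iota\bar\psi)(x)=2\tr[\bar\psi(x)\Gamma(x)],
\]
with $\psi^*$ treated like $\bar\psi$, and $\bar\psi^*$ like $\psi$. This is a form of the momentum space taste basis \cite{STW,GS}.

The sixteen values of $\Gamma$ form an orthogonal basis of the $4\times4$ matrices:
\begin{equation}\label{compl}
\sum_{x\in\{0,a\}^4}\Gamma(x)\tr[\Gamma(x)^\dagger\psi]=4\psi .
\end{equation}
So $\iota$ maps the fields $\psi$ with momenta $|p_\mu|<\frac\pi{2a}$ unitarily onto the staggered fields. It carries $\sigma(p/\Lambda)$ to $\sigma_\Lambda$ and, by the definition of $\eta_\mu$, it carries $\frac ia\sum_\mu\gamma_\mu h(ap_\mu)$ to $D(1)$. Moreover $\Gamma(x)(\iota\psi)(x)$ is eight times the orthogonal projection of $\psi(x)$ on the line through $\Gamma(x)$. Hence $\iota$ commutes with $\cG$, if $\cG$ acts on $\psi$ by the formulas given for $\Psi$.

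It follows that in every regularization $Q$, $\Delta_\Lambda$ and $\dot{\mathbf P}$ act on $L\circ\iota$ as translation invariant continuum operators. The kernel of $\dot{\mathbf P}$ becomes
\[
\dot C^{a,\Lambda}_{\alpha\beta}(p)=-\partial_\Lambda\sigma(p/\Lambda)\,C^a_{\alpha\beta}(p),
\]
where $C^a_{\alpha\beta}$ is the free propagator between the fields $\alpha$ and $\beta$. For $a=0$ we let $C^0$ and $Q$ be the continuum expressions. The entries of $C^0$ are $\delta_{\mu\nu}/p^2$, $ip_\mu/p^2$ and $(i\gamma\cdot p+m)^{-1}$.

Let $\varphi=(\varphi_1,\dots,\varphi_n)$ be a list of components of fields, antifields and $\Theta$, and let $d(\varphi)$ be the sum of their dimensions. We denote by $\cL^{a,\Lambda}_{l,\varphi}(p_1,\dots,p_n;m)$ the corresponding $n$-linear part of $L_l^{a,\Lambda}\circ\iota$, evaluated per unit volume on plane waves with $\sum p_i=0$. It is smooth in $p$ and $m$.

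Fix arbitrary $l_{\max}$, $N\ge2l_{\max}+5$ and $K\ge3$. We consider only
\begin{equation}\label{range}
l\le l_{\max},\qquad n+2l\le N,\qquad|p_i|\le K\Lambda,\qquad|m_f|\le K,\qquad\Lambda\le\Lambda_0:=\frac1{NKa},
\end{equation}
and take $a$ so small that $\Lambda_0\ge1$. Invariance under $2a\mathbb Z^4$ conserves momentum modulo $\pi/a$. A sum of $N$ momenta in the range (\ref{range}) has length at most $1/a$, so in this range momentum is conserved exactly. Thus (\ref{FE}) becomes $\partial_\Lambda\cL^{a,\Lambda}_{l,\varphi}=\cF^{a,\Lambda}_{l,\varphi}$ with
\begin{equation}\label{FEn}
\begin{split}
\cF_{l,\varphi}(p)={}&\frac12\sum_{\alpha,\beta}\pm\int\frac{d^4k}{(2\pi)^4}\,\dot C_{\alpha\beta}(k)\,\cL_{l-1,\alpha\beta\varphi}(k,-k,p)\\
&-\frac12\sum\pm\,\cL_{l_1,\varphi'\alpha}(p',q)\,\dot C_{\alpha\beta}(q)\,\cL_{l_2,\beta\varphi''}(-q,p'').
\end{split}
\end{equation}
The second sum runs over $\alpha,\beta$, over $l_1+l_2=l$ and over the splittings of $\varphi$ into $\varphi',\varphi''$, with $q=-\sum p'_i$. The signs come from reordering odd fields and are the same in all regularizations. We call the two lines the loop term and the tree term. The terms of (\ref{ST}) containing $\Delta_\Lambda$ have the same form, with $\sigma(\cdot/\Lambda)$ in place of $\dot C$ and with $\alpha,\beta$ a field and its antifield.

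\begin{lemma}\label{Lsym}
Suppose that $S$ is $\cG$-invariant up to order $\hbar^l$.

(i) The functions $\cL_{l,\varphi}$ are $\cG$-invariant, with (\ref{shift}) acting as $\psi\to\psi\gamma_\mu$, $\bar\psi\to\gamma_\mu\bar\psi$ without translation. They vanish unless the ghost number and the quark number of $\varphi$ are zero. They also vanish if exactly one leg differs from $\Theta$, and if $l=0$, $n\le2$.

(ii) For staggered quarks
\begin{equation}\label{parity}
\cL_{l,\varphi}(-p;-m)=(-1)^{d(\varphi)}\cL_{l,\varphi}(p;m).
\end{equation}
\end{lemma}

\begin{proof}
(i) The cutoff propagators are invariant, and a translation acts trivially when $\sum p_i=0$. A single coloured leg cannot form a singlet. At order $\hbar^0$ the interaction $V$ starts with cubic terms.

(ii) Compose (\ref{rot}) for $O=-1$, $\Omega_O=\gamma_5$, with (\ref{flip}) for all flavours. The result reverses $x$ and $m$. It multiplies $\psi,\bar\psi$ by $i$, their antifields by $-i$, $A,A^*,\Theta$ by $-1$, and $c,c^*$ by $1$. In each case the factor is $e^{-i\pi(d-\mathrm{gh})}$, with $\mathrm{gh}$ the ghost number, and the ghost numbers add up to zero.
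\end{proof}

A dimension parity like (\ref{parity}) was used for Wilson quarks by Frezzotti and Rossi \cite{FR}. By (i), $d(\varphi)$ is an integer. Also, (\ref{FEn}) contains only functions in the range (\ref{range}) which have smaller $l$, or the same $l$ and smaller $n$. Our inductions follow this order.

\section{Renormalization of staggered lattice QCD}\label{S3}

From now on $\cP$ denotes a polynomial with nonnegative coefficients which may change from line to line. Polynomials and constants may depend on the regularization and on $N_c,N_f,n_r,N,K$, but not on $a$ or $\Lambda$. We abbreviate any quantity $a^\kappa\cP(\log\frac1a)$ by $\epsilon(a)$.

For $\Lambda\ge1$ we treat the masses like momenta. Let $\partial^w$ be a derivative in the independent momenta and the masses. For a function $f$ with legs $\varphi$ put
\[
\|f\|_\Lambda=\max_{|w|\le5}\ \sup_{|p_i|\le K\Lambda,\ |m_f|\le K}\Lambda^{d(\varphi)+|w|-4}\,|\partial^wf(p;m)| .
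\]
The Taylor coefficient $\partial^wf(0;0)$ is said to have dimension $d(\varphi)+|w|$. Let $T_\omega f$ be the part of the Taylor series of dimension at most $\omega$, and let $T=T_4$. We call $Tf$ the relevant part of $f$. Families of polynomials are identified with local functionals. For $\lambda,\Lambda\ge1$ we have
\begin{equation}\label{Taylor}
\|Tf\|_\Lambda\le\mathrm{const}\,\|f\|_\lambda\quad(\lambda\le\Lambda),\qquad
\|(1-T)f\|_\Lambda\le\mathrm{const}\,\Big(\frac\Lambda\lambda\Big)^{\kappa}\|f\|_\lambda\quad(\lambda\ge\Lambda),
\end{equation}
where for $\kappa=2$ we assume that $f$ has the parity (\ref{parity}). The first bound is immediate, and so is the second for derivatives with $d(\varphi)+|w|\ge4+\kappa$. For the other derivatives, note that $(1-T)f$ has no Taylor coefficient of dimension below $4+\kappa$, since (\ref{parity}) excludes odd dimensions. Taylor's formula, with remainder of total order $4+\kappa-d(\varphi)\le5$, then gives the bound.

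\subsection{Propagator bounds and boundary values}

\begin{lemma}\label{Lprop}
For $1\le\Lambda\le\Lambda_0$, and for all $\Lambda\ge1$ if $a=0$,
\[
|\partial^w\dot C^{a,\Lambda}_{\alpha\beta}|\le\mathrm{const}\,\Lambda^{d(\alpha\beta)-5-|w|},\qquad
|\partial^w(\dot C^{a,\Lambda}_{\alpha\beta}-\dot C^{0,\Lambda}_{\alpha\beta})|\le\mathrm{const}\,(a\Lambda)^\kappa\Lambda^{d(\alpha\beta)-5-|w|}.
\]
For $\Lambda\le1$ and fixed $m_f>0$, the momentum derivatives obey the same bounds with $d'$ in place of $d$ and $a^\kappa$ in place of $(a\Lambda)^\kappa$.
\end{lemma}

\begin{proof}
The function $\Lambda^{5-d(\alpha\beta)}\dot C_{\alpha\beta}$ depends only on $p/\Lambda$, $m/\Lambda$ and $a\Lambda$, and it is supported in $1\le|p|/\Lambda\le2$. These variables range over a compact set. On this set the rescaled symbols to be inverted are smooth and invertible, also at $a\Lambda=0$. Together with their derivatives, all rescaled symbols differ from their values at $a\Lambda=0$ by $O((a\Lambda)^\kappa)$. This proves the first claim, and the second for gluons and ghosts. For $m_f>0$ the quark propagator is smooth on $|p|\le2$ and converges there, with its derivatives, at the rate $a^\kappa$. This gives the exponent $-1-|w|=d'(\psi\bar\psi)-5-|w|$.
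\end{proof}

The modes above $\Lambda_0$ are integrated out in one step. They include the gluons of momentum near $\pi/a$ which change the taste of a quark.

\begin{lemma}\label{Lbdry}
(i) $\|\cL^{a,\Lambda_0}_{l,\varphi}\|_{\Lambda_0}$ is bounded by a polynomial in $|z^{(1)}|,\dots,|z^{(l)}|$ with coefficients independent of $a$.

(ii) If $d(\varphi)\le4$, a tree graph of (\ref{eff}) with at least one internal line does not contribute to $\cL^{a,\Lambda}_{l,\varphi}$ near $p=0$.
\end{lemma}

\begin{proof}
(i) In lattice units the cutoff $a\Lambda_0$ is a fixed number. The propagators are smooth periodic functions of the momentum and smooth in $am$, and the vertices have finite range. Each of the finitely many graphs therefore equals $a^{d(\varphi)-4}$ times a monomial in the $z^{(l')}$ times a fixed smooth function of $(ap,am)$. The argument $(ap,am)$ stays in a fixed compact set.

(ii) Let $p$ be near $0$. An internal quark line of a tree then carries a momentum near $\frac\pi a\mathbb Z^4$, or near $\frac{2\pi}a\mathbb Z^4$ for Wilson quarks. There its cutoff propagator vanishes. So suppose that there is no such line. Since $d(\varphi)\le4$, at most two external legs are quarks or quark antifields, and at most one vertex has such legs. On one side of any internal line there are then only gluon and ghost vertices, which conserve momentum modulo $2\pi/a$. The propagator of this line vanishes too.
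\end{proof}

\subsection{The relevant terms}

Let $\cR$ be the finite-dimensional space of local functionals of dimension at most four and ghost number zero which are $\cG_0$-invariant in the sense of Lemma \ref{Lsym}. It does not depend on the regularization. Let $\cN X$ denote the following data of a functional $X$:
\begin{itemize}
\item the relevant parts of its coefficients with legs $A^*c$, $c^*cc$, $\bar\psi\psi$, $\Theta\bar\psi\psi$ and $\Theta\cdots\Theta$;
\item the number $\sum_{\mu,\nu}\partial_{p_\nu}^2X_{A_\mu A_\mu}$ at $p=m=0$, averaged over colour.
\end{itemize}
Let $s^0$ be the continuum BRST transformation: $s^0A=\partial c+[A,c]$, and the other fields transform as before with $Z_c=1$. The classical continuum action is
\[
S^0=S^0_{\rm inv}+\int\Phi^*\cdot s^0\Phi,\qquad S^0_{\rm inv}=\int\tfrac14F_{\mu\nu}\cdot F_{\mu\nu}+\tr\bar\psi\,\big(\gamma\cdot(\partial+A)+m+\Theta\big)\psi .
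\]
Let $V^0$ be its part of degree at least three, and put $bX=(S^0,X)_\Delta$ with the continuum bracket.

The next lemma is the familiar algebraic step in the renormalization of gauge theories (compare \cite{R2}), combined with the symmetry argument of \cite{GS}. We prove it using the lattice symmetries only.

\begin{lemma}\label{Lalg}
Let $X\in\cR$.

(i) Its parts with legs $A^*c$, $c^*cc$ and $\bar\psi\psi$ are linear combinations of the integrals of
\[
A^*\cdot\partial c,\qquad c^*\cdot c^2,\qquad\tr\bar\psi_f\gamma\cdot\partial\psi_f,\qquad\tr\bar\psi_f\psi_f,\qquad m_{f'}\tr\bar\psi_f\psi_f .
\]
Its part with legs $\Theta\bar\psi\psi$ is $\int\tr\bar\psi(z\Theta)\psi$ for a linear map $z$ of $\mathcal E$.

(ii) If $bX=0$ and $\cN X=0$, then $X=0$.
\end{lemma}

\begin{proof}
(i) The $A^*c$ coefficient is a hypercubic vector of degree at most one in $(p,m)$, hence a multiple of $p_\mu$. The only invariant antisymmetric product on $su(N_c)$ is the Lie bracket, up to a factor. By Schur's lemma the quark coefficients are trivial in colour and replica. The $\bar\psi\psi$ coefficient is diagonal in flavour. By (\ref{shift}) it commutes with right multiplication by every $\gamma_\mu$, so it is trivial in taste. Write it as $X_0(m)+\sum X_\mu p_\mu$ with spin matrices $X_0,X_\mu$. The reflections have $\Omega_O=\gamma_\nu\gamma_5$, and these generate all spin matrices. They commute with $X_0$ and with each $\gamma_\mu X_\mu$, which are therefore scalars. Permutations of the axes make the four scalars $\gamma_\mu X_\mu$ equal.

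(ii) By dimension and ghost number, $X$ is at most linear in the antifields. Write $X=X'+\int\Phi^*\cdot t\Phi$, where $X'$ depends only on $A,\psi,\bar\psi,\Theta$, and $t$ is an odd derivation. Colour symmetry, quark number and $\cN X=0$ leave
\[
tc=0,\qquad tA_\mu=\alpha_\mu(A,c)+\beta_\mu(\Theta)\,c,\qquad t\psi=\rho\,c\psi,\qquad t\bar\psi=\bar\psi c\,\rho'.
\]
Here $\alpha_\mu$ is bilinear, $\beta_\mu$ is linear, neither contains derivatives, and $\rho,\rho'$ are constant matrices which do not act on colour. The part of $bX=0$ linear in the antifields says $s^0t+ts^0=0$. Applied to $A_\mu$ and evaluated at $A=0$, this gives $\alpha_\mu(\partial c,c)+\beta_\mu(\Theta)c^2=0$. At a given point $c$, $\partial c$ and $\Theta$ are independent, so $\alpha=\beta=0$. Applied to $\psi$ and $\bar\psi$, it gives $\rho c^2\psi=0$ and $\bar\psi c^2\rho'=0$. Thus $t=0$, and what remains of $bX=0$ is $s^0X'=0$.

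Suppose $X'\ne0$, and consider a nonzero coefficient with the least number $n$ of legs. It has a gluon leg, since $\cN X'=0$. The lowest order of $s^0X'=0$ shows that it is transverse in each gluon leg.

If $n\ge3$, differentiate the transversality relation at zero gluon momentum. This shows that the coefficient vanishes whenever one gluon momentum does. The coefficient with legs $A\bar\psi\psi$ is constant, hence zero. In all other cases there are at least two gluon legs, by colour symmetry, and their momenta $p_1,p_2$ are independent. A polynomial of degree at most one which vanishes for $p_1=0$ and for $p_2=0$ is zero.

If $n=2$, hypercubic symmetry gives the form
\[
(\xi_0(m)+\xi_1p^2+\xi_2p_\mu^2)\,\delta_{\mu\nu}+\xi_3p_\mu p_\nu .
\]
Transversality forces $\xi_0=\xi_2=0$ and $\xi_3=-\xi_1$. The last component of $\cN$ is then $24\xi_1$, so $\xi_1=0$. In both cases we have a contradiction.
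\end{proof}

\begin{lemma}\label{Ltree}
In every regularization $TL_0^{a,\Lambda}=V^0$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lbdry}(ii) it suffices to show that $T(S\circ\iota)=S^0$ at order $\hbar^0$. Since $c\,\iota\psi=\iota(c\psi)$, the transformation $s$ acts on slowly varying fields. There it equals $s^0$, which raises the dimension by one, plus terms which raise it by more. This settles the antifield terms.

Let $S_{\rm inv}$ be the rest of $S\circ\iota$, and put $X=TS_{\rm inv}-S^0_{\rm inv}\in\cR$. The quadratic part of $X$ vanishes by our assumptions on $M$ and $D(1)$. So does its $\Theta\bar\psi\psi$ part. Indeed, for constant fields (\ref{compl}) shows that in (\ref{bil}) the sum $\sum_v2^{-\sum|v_\mu|}\Psi(x+av)$ equals $8\psi$, and that the average of $\bar\Psi$ is $\bar\psi/2$. Hence $\cN X=0$. If $X\ne0$, then $sS_{\rm inv}=0$ and $s^0S^0_{\rm inv}=0$ imply that $s^0$ annihilates the part of $X$ of lowest dimension. This contradicts Lemma \ref{Lalg}(ii).
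\end{proof}

\subsection{Renormalizability}

We impose the same renormalization conditions in all regularizations:
\begin{equation}\label{rc}
\cN L_l^{a,1}=0\qquad\text{for all }l\ge1 .
\end{equation}

\begin{theorem}\label{T1}
In every regularization there is a unique choice of the constants in (\ref{bare}) for which (\ref{rc}) holds. With this choice, the following statements hold in the range (\ref{range}) for sufficiently small $a$.

A) Counterterms. The action is $\cG$-invariant, and $|z^{(l)}|\le\cP(\log\frac1a)$. For staggered quarks $m_f^c=0$, and $Z_{ff'}=0$ for $f\ne f'$.

B) Convergence and universality. There is a solution $\cL^{0,\Lambda}_{l,\varphi}$, $\Lambda\ge1$, of the flow equations with $a=0$ which is the same for all regularizations and satisfies
\begin{align}
\|\cL^{0,\Lambda}_{l,\varphi}\|_\Lambda&\le\cP(\log\Lambda),&&1\le\Lambda<\infty,\label{B0}\\
\|\cL^{a,\Lambda}_{l,\varphi}-\cL^{0,\Lambda}_{l,\varphi}\|_\Lambda&\le(a\Lambda)^\kappa\,\cP(\log\tfrac1a),&&1\le\Lambda\le\Lambda_0.\label{Bd}
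\end{align}
\end{theorem}

\noindent\emph{Remarks.} The conditions (\ref{rc}) do not involve $l_{\max}$, $N$ or $K$, so neither do the constants. Part A) says that staggered QCD is renormalized by rescaling the coupling, the masses and the fields. At fixed $\Lambda$ we may let $a\to0$ in (\ref{ST}), so the limit obeys the continuum Slavnov--Taylor identity.

\subsection{Proof of Theorem \ref{T1}}

\begin{proof}
We assume the theorem for loop orders below $l$ and prove it at order $l$.

\medskip\noindent\emph{Step 1: the right-hand side of the flow equation.} Suppose that (\ref{B0}) and (\ref{Bd}) hold for the functions which occur in $\cF_{l,\varphi}$. Then these functions also satisfy $\|\cL^{a,\lambda}\|_\lambda\le\cP(\log\frac1a)$ for $1\le\lambda\le\Lambda_0$. On the support of $\dot C^{a,\lambda}$ we have $|k|,|q|\le2\lambda$, so all arguments lie in the domain of the norms. By Lemma \ref{Lprop}, the powers of $\lambda$ in the loop term and in the tree term are
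\begin{gather*}
4+[d(\alpha\beta)-5]+[4-d(\alpha\beta\varphi)]=3-d(\varphi),\\
[4-d(\varphi'\alpha)]+[d(\alpha\beta)-5]+[4-d(\beta\varphi'')]=3-d(\varphi).
\end{gather*}
Each derivative lowers the power by one. As in \cite{BK}, we write $\cF^a-\cF^0$ as a sum of terms in each of which exactly one factor is a difference. That factor supplies $(a\lambda)^\kappa$. Hence
\begin{equation}\label{Fb}
\|\cF^{0,\lambda}_{l,\varphi}\|_\lambda\le\frac{\cP(\log\lambda)}\lambda,\qquad
\|\cF^{a,\lambda}_{l,\varphi}-\cF^{0,\lambda}_{l,\varphi}\|_\lambda\le\frac{(a\lambda)^\kappa}\lambda\,\cP(\log\tfrac1a).
\end{equation}
The tree term vanishes for $\sum|p_i|<\lambda$. The Taylor coefficients of $\cF_{l,\varphi}$ therefore come from the loop term alone, and for them (\ref{Fb}) already follows from the theorem at order $l-1$.

\medskip\noindent\emph{Step 2: the counterterms, for $l\ge1$.} Let $\tilde L_l$ be $L_l$ computed with $z^{(l)}=0$. Let $V'_l$ be the part of $V$ of order $\hbar^l$ which is linear in $z^{(l)}$. The difference $L_l-\tilde L_l$ is a sum of trees with one vertex from $V_l'$. By Lemma \ref{Lbdry}(ii),
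\begin{equation}\label{ct}
\cN L_l^{a,\Lambda}=\cN\tilde L_l^{a,\Lambda}+\cN V'_l .
\end{equation}
Here $T\tilde L_l\in\cR$. In the basis of Lemma \ref{Lalg}(i), the components of $\cN V_l'$ are the coefficients of $\hbar^l$ in
\[
Z_c-Z_A,\quad-Z_c,\quad Z_f,\quad m^c_f,\quad Z_{ff'},\quad Z_\Theta,\quad\mathcal C,\quad24(Z_g+2Z_A).
\]
This linear system is invertible, so (\ref{rc}) has a unique solution $z^{(l)}$.

Since $\tilde L_l$ is $\cG$-invariant, the new term of $Z_\Theta$ commutes with $\cG$ and the new term of $\mathcal C$ is invariant. For staggered quarks, (\ref{flip}) excludes $\bar\psi_f\psi_f$ and $m_{f'}\bar\psi_f\psi_f$, $f'\ne f$, from $T\tilde L_l$. The corresponding constants thus vanish. It follows that $S$ is $\cG$-invariant up to order $\hbar^l$.

By (\ref{rc}), $\cN L_l^{a,\Lambda_0}=\int_1^{\Lambda_0}\cN\cF_l^{a,\lambda}\,d\lambda$. By Step 1, a component of dimension $\omega\le4$ is bounded by
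\[
\cP(\log\tfrac1a)\int_1^{\Lambda_0}\lambda^{3-\omega}d\lambda\le a^{\omega-4}\cP(\log\tfrac1a).
\]
Lemma \ref{Lbdry}(i) gives the same bound for $\cN\tilde L_l^{a,\Lambda_0}$. Now (\ref{ct}) at $\Lambda=\Lambda_0$ yields $|z^{(l)}|\le\cP(\log\frac1a)$, which completes A). Applying Lemma \ref{Lbdry}(i) again we find, also for $l=0$,
\begin{equation}\label{init}
\|\cL_{l,\varphi}^{a,\Lambda_0}\|_{\Lambda_0}\le\cP(\log\tfrac1a).
\end{equation}

\medskip\noindent\emph{Step 3: the remaining relevant terms.} Let $R_l^a=TL_l^{a,1}\in\cR$. We claim that there is $R_l^0\in\cR$, independent of the regularization, such that
\begin{equation}\label{Rb}
|R_l^a-R_l^0|\le\epsilon(a).
\end{equation}
For $l=0$ this is Lemma \ref{Ltree}, with $R^0_0=V^0$.

Let $l\ge1$, and apply $T_5$ to (\ref{ST}) at $\Lambda=1$. Only coefficients of (\ref{ST}) with at most five legs occur, so we stay in the range (\ref{range}). Near $p=0$ the factor $\sigma$ in the bracket equals $1$. The operator $Q$ raises the dimension of a Taylor coefficient by at least one. The bracket of terms of dimensions $\omega_1$ and $\omega_2$ has dimension $\omega_1+\omega_2-3$, and by Lemma \ref{Ltree} $L_0$ has no term of dimension below four. On the left-hand side, therefore, only the relevant part of $L_l$ survives:
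\begin{equation}\label{STrel}
b_aR_l^a=T_5Y_l^{a,1},\qquad b_aX:=T_5\big[QX+(L_0^{a,1},X)_\Delta\big].
\end{equation}
This is a linear equation between fixed finite-dimensional spaces.

The Taylor coefficients of $Q$ converge at the rate $a^\kappa$. By the theorem at order zero, those of $L_0^{a,1}$ which enter (\ref{STrel}) converge at the rate $\epsilon(a)$ to those of $L_0^{0,1}$. Near $p=0$ we have $L_0^{0,1}=V^0$, by formula (\ref{def0}) below and because $\cF_0$ consists of the tree term only. Hence $\|b_a-b\|\le\epsilon(a)$ on $\cR$. The functional $Y_l$ contains only lower loop orders, so $|T_5Y_l^{a,1}-T_5Y_l^{0,1}|\le\epsilon(a)$.

By Lemma \ref{Lalg}(ii), the restriction of $b$ to $\cR\cap\ker\cN$ has a linear left inverse $E$, which we fix once and for all. Since $R_l^a$ lies in this subspace,
\[
R_l^a=E\,T_5Y_l^{a,1}-E\,(b_a-b)R_l^a .
\]
For small $a$ this shows first that $R_l^a$ is bounded, and then that (\ref{Rb}) holds with $R_l^0=E\,T_5Y_l^{0,1}$. In the limit $a\to0$ we also obtain
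\begin{equation}\label{R0}
bR_l^0=T_5Y_l^{0,1},\qquad\cN R_l^0=0 .
\end{equation}

\medskip\noindent\emph{Step 4: integration.} We now ascend in $n$, so that (\ref{Fb}) is available, and we suppress the indices $l,\varphi$. Integrating the relevant part from $1$ and the remainder from $\Lambda_0$ gives
\[
\cL^{a,\Lambda}=R^a+\int_1^\Lambda T\cF^{a,\lambda}d\lambda+(1-T)\cL^{a,\Lambda_0}-\int_\Lambda^{\Lambda_0}(1-T)\cF^{a,\lambda}d\lambda .
\]
We define
\begin{equation}\label{def0}
\cL^{0,\Lambda}=R^0+\int_1^\Lambda T\cF^{0,\lambda}d\lambda-\int_\Lambda^\infty(1-T)\cF^{0,\lambda}d\lambda .
\end{equation}
By (\ref{Taylor}) with exponent $1$ and by (\ref{Fb}), the last integral converges and (\ref{B0}) holds. The function (\ref{def0}) solves the flow equation with $a=0$, and its definition does not refer to the regularization.

For staggered quarks $\cF^{a,\lambda}$ has the parity (\ref{parity}), and so has its limit $\cF^{0,\lambda}$. In both cases we may thus use (\ref{Taylor}) with exponent $\kappa$. Subtracting the two formulas and inserting (\ref{Fb}), (\ref{init}) and (\ref{Rb}), we get
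\begin{align*}
\|\cL^{a,\Lambda}-\cL^{0,\Lambda}\|_\Lambda\le{}&\cP(\log\tfrac1a)\Big[a^\kappa+\int_1^\Lambda(a\lambda)^\kappa\frac{d\lambda}\lambda+\Big(\frac\Lambda{\Lambda_0}\Big)^\kappa+\int_\Lambda^{\Lambda_0}\Big(\frac\Lambda\lambda\Big)^\kappa(a\lambda)^\kappa\frac{d\lambda}\lambda\Big]\\
&+\int_{\Lambda_0}^\infty\Big(\frac\Lambda\lambda\Big)^\kappa\cP(\log\lambda)\frac{d\lambda}\lambda .
\end{align*}
Since $\Lambda_0=1/(NKa)$, each term is at most $(a\Lambda)^\kappa\cP(\log\frac1a)$. This is (\ref{Bd}).
\end{proof}

\section{Restoration of $O(4)$ and taste symmetry}\label{S4}

On the staggered lattice a rotation must act on spin and taste together. Let $\widehat\cG$ be the compact group generated by the taste rotations (\ref{taste}) of $\psi,\bar\psi$ and by
\[
\psi(x)\to\Omega_O\psi(O^{-1}x),\qquad\bar\psi(x)\to\bar\psi(O^{-1}x)\Omega_O^\dagger,\qquad O\in O(4).
\]
Under $O$ the field $A$ is a vector and $c$ is a scalar. The antifields and $\Theta$ transform accordingly.

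\begin{theorem}\label{T2}
The functions $\cL^{0,\Lambda}_{l,\varphi}$ are $\widehat\cG$-invariant. Consequently, for staggered quarks, $g\in\widehat\cG$ and $1\le\Lambda\le\Lambda_0$,
\[
\|(g\cL^{a,\Lambda})_{l,\varphi}-\cL^{a,\Lambda}_{l,\varphi}\|_\Lambda\le(a\Lambda)^2\,\cP(\log\tfrac1a).
\]
\end{theorem}

\begin{proof}
The continuum propagators, $\sigma$ and $S^0$ are invariant, and $T$, $T_5$ and $b$ commute with $\widehat\cG$. By (\ref{def0}) and induction, it suffices to show that $R_l^0$ is invariant when all lower loop orders are. This is clear for $l=0$.

For $l\ge1$ let $\bar R$ be the average of $R_l^0$ over $\widehat\cG$. The group $\widehat\cG$ commutes with colour and replica rotations, and it contains the other generators of $\cG_0$ as they act in Lemma \ref{Lsym}. So $\bar R\in\cR$. The kernel of $\cN$ is stable under $\widehat\cG$, so $\cN\bar R=0$. By the induction hypothesis $Y_l^{0,1}$ is invariant, and (\ref{R0}) gives $b\bar R=bR_l^0$. Lemma \ref{Lalg}(ii) now shows $R_l^0=\bar R$. The stated bound follows from (\ref{Bd}).
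\end{proof}

\section{Correlation functions and the fourth root}\label{S5}

\subsection{Removal of the infrared cutoff}

We fix masses $m_f>0$ and introduce sources $J=(J_A,\bar\zeta,\zeta)$ through
\[
\langle J,\Phi\rangle=\langle\iota J_A,A\rangle+\langle\iota\bar\zeta,\chi\rangle+\langle\bar\chi,\iota\zeta\rangle .
\]
Define $H^{a,\Lambda}$ by (\ref{eff}) with $V+\langle J,\Phi\rangle$ in place of $V$. Its value $W^{a,\Lambda}(J,\Theta)$ at $\Phi=\Phi^*=0$ generates the connected correlation functions of gluons, quarks and bilinears.

Let $t_1,\dots,t_k$ be test functions with Fourier transforms in $C_c^\infty(\mathbb R^4)$, each of which is a source of type $J$ or $\Theta$. We write $W_l^{a,\Lambda}(t)$ for the part of $W^{a,\Lambda}$ of order $\hbar^l$ which is linear in each $t_i$. From here on $\cP$ may also depend on the masses and the test functions.

\begin{theorem}\label{T3}
For every $l$, every regularization and all sufficiently small $a$, the limit $W_l^a(t)=\lim_{\Lambda\to0}W_l^{a,\Lambda}(t)$ exists. There is $W_l^0(t)$, the same for all regularizations, such that
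\begin{equation}\label{Wb}
|W_l^a(t)-W_l^0(t)|\le a^\kappa\,\cP(\log\tfrac1a).
\end{equation}
It is invariant under $\widehat\cG$ and under all translations of $\mathbb R^4$.
\end{theorem}

We continue $\cL^{0,\Lambda}$ to $0<\Lambda<1$ by integrating the flow equations downwards from $\Lambda=1$. For fixed $\Lambda$ the interval of integration is compact, so by induction $\cL^{a,\Lambda}\to\cL^{0,\Lambda}$ together with the derivatives of order at most five. Hence (\ref{ST}) holds for $a=0$ at every $\Lambda>0$.

For a family $f^{a,\Lambda}(p)$ defined for small $a\ge0$ and $0<\Lambda\le1$, we write $f=O^*(\Lambda^r)$ if
\[
|\partial^wf^{a,\Lambda}|\le\Lambda^{r-|w|}\cP(\log\tfrac1\Lambda),\qquad
|\partial^w(f^{a,\Lambda}-f^{0,\Lambda})|\le\epsilon(a)\,\Lambda^{r-|w|}\cP(\log\tfrac1\Lambda)
\]
for $|p_i|\le K\Lambda$ and all momentum derivatives with $|w|\le5$. The exponents add under multiplication, and Lemma \ref{Lprop} says $\dot C_{\alpha\beta}=O^*(\Lambda^{d'(\alpha\beta)-5})$. Theorem \ref{T3} rests on the following bound.

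\begin{lemma}\label{LIR}
If $\varphi$ contains no $\Theta$, then $\cL_{l,\varphi}=O^*(\Lambda^{4-d'(\varphi)})$.
\end{lemma}

\subsection{Proof of Lemma \ref{LIR}}

\begin{proof}
We use the same order of induction. The power counting of Step 1, with $d'$ in place of $d$, gives $\cF_{l,\varphi}=O^*(\Lambda^{3-d'(\varphi)})$. If $d'(\varphi)+|w|\ge4$, we integrate from $1$ down to $\Lambda$. Theorem \ref{T1} controls the initial value, and the required bounds follow.

It remains to treat $d'(\varphi)+|w|\le3$. Group each antifield with the ghosts which compensate its ghost number. Then $A^*c$ has infrared dimension $3$ and $c^*cc$ has $4$. Each of $\psi$, $\bar\psi$, $\psi^*c$, $\bar\psi^*c$ has infrared dimension $2$, and these occur in pairs. So only $\varphi=AA$, $AAA$ and $A^*c$ are left. By the symmetry $O=-1$, the first of these functions is even in $p$ and the other two are odd. By Taylor's formula and the bounds already obtained, it is enough to prove
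\begin{equation}\label{gm}
\cL_{l,AA}(0)=O^*(\Lambda^2).
\end{equation}

This gluon mass term is fixed by the Slavnov--Taylor identity, as Ellwanger \cite{Ell} observed for continuum flows. It vanishes for $l=0$. For $l\ge1$ take the coefficient of (\ref{ST}) with legs $Ac$. The bracket with $L_0$ does not contribute, by Lemma \ref{Lsym}(i). The term $QL_l$ consists of $\cL_{l,AA}(p)$ contracted with the symbol of $\nabla$, and of $\cL_{l,A^*c}(p)$ contracted with $M(p)=O(p^2)$. Its first derivative at $p=0$ is therefore $\pm i\cL_{l,AA}(0)$, for every $a\ge0$.

The right-hand side $Y_l$ contains only lower loop orders. The infrared dimensions of a field and its antifield always add up to $3$. Hence the $Ac$ coefficient of $\Delta_\Lambda L_{l-1}$ is $O^*(\Lambda^{4+4-2-3})$, and that of each bracket is $O^*(\Lambda^{8-2-3})$. Both are $O^*(\Lambda^3)$, and one derivative gives (\ref{gm}).
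\end{proof}

\subsection{Proof of Theorem \ref{T3}}

\begin{proof}
Choose $K$ larger than the masses and so large that the Fourier transforms of the $t_i$ are supported in $|p|<K$. Choose $N\ge2l_{\max}+k+5$.

Let $I\subset\{1,\dots,k\}$ be nonempty and let $\varphi$ be a list of $n\ge0$ fields and antifields, with $n+|I|+2l\le N$. Denote by $\cH^{a,\Lambda}_{l,I,\varphi}(p_1,\dots,p_n)$ the part of $H^{a,\Lambda}\circ\iota$ of order $\hbar^l$ which is linear in each $t_i$, $i\in I$, evaluated on plane waves. The momenta are now unconstrained. The source-free part of $H$ is $L$ at $\Theta=0$.

Completing the square in (\ref{eff}) at $\Lambda=1$ gives
\[
H^{a,1}(\Phi)=L^{a,1}(\Phi-\Phi_J)+\langle J,\Phi\rangle-\tfrac12\langle J,\Phi_J\rangle,\qquad\Phi_J=\iota\big((1-\sigma)C^aJ\big).
\]
Apart from the two explicit terms, $\cH^{a,1}_{l,I,\varphi}$ is thus the integral of a function $\cL^{a,1}_l$ with $n+|I|$ legs against test functions supported in $|p|<K$. These test functions converge, with all derivatives, at the rate $a^\kappa$. We use momentum conservation to eliminate the momentum of one of them. Theorem \ref{T1} then shows that $\cH^{a,1}_{l,I,\varphi}$ and its derivatives up to order five converge at the rate $\epsilon(a)$ on $|p_i|\le K$. The limit does not depend on the regularization. We continue it to $\Lambda<1$ by the flow equation with $a=0$.

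The functional $H$ satisfies (\ref{FE}). We claim that
\begin{equation}\label{Hb}
\partial_\Lambda\cH_{l,I,\varphi}=O^*(\Lambda^{-d'(\varphi)})\quad(n\ge0),\qquad\cH_{l,I,\varphi}=O^*(\Lambda^{1-d'(\varphi)})\quad(n\ge1).
\end{equation}
We ascend in $|I|$, then in $l$, then in $n$. The right-hand side of the flow equation has three kinds of terms.
\begin{itemize}
\item The loop term has order $l-1$. Its exponent is
\[
4+[d'(\alpha\beta)-5]+[1-d'(\alpha\beta\varphi)]=-d'(\varphi).
\]
\item A tree term may have all sources in one factor. The other factor is a function $\cL$ with at least two legs, and with at least three if its loop order is zero. So the factor $\cH$ comes earlier in the induction. By Lemma \ref{LIR} the exponent is
\[
[1-d'(\varphi'\alpha)]+[d'(\alpha\beta)-5]+[4-d'(\beta\varphi'')]=-d'(\varphi).
\]
\item A tree term may have sources in both factors, each of which then has fewer than $|I|$. The momentum of the connecting line is now integrated. The exponent is
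\[
4+[1-d'(\varphi'\alpha)]+[d'(\alpha\beta)-5]+[1-d'(\beta\varphi'')]=1-d'(\varphi),
\]
which is better than required.
\end{itemize}
This proves the first bound in (\ref{Hb}). For $n\ge1$ we have $d'(\varphi)\ge1$, and integration from $1$ down to $\Lambda$ gives the second.

For $n=0$ and $I=\{1,\dots,k\}$, the first bound reads
\[
|\partial_\Lambda W_l^{a,\Lambda}(t)|\le\cP(\log\tfrac1\Lambda),\qquad|\partial_\Lambda(W_l^{a,\Lambda}-W_l^{0,\Lambda})(t)|\le\epsilon(a)\,\cP(\log\tfrac1\Lambda).
\]
Both right-hand sides are integrable on $(0,1]$. So the limits $\Lambda\to0$ exist, also for $a=0$, and they satisfy (\ref{Wb}).

By Theorem \ref{T2} the initial values $\cH^{0,1}$ are invariant when $\widehat\cG$ acts on fields and test functions together. They are also invariant under translations, because $\cL^{0,1}$ conserves momentum. The continuum flow preserves both properties.
\end{proof}

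\subsection{The fourth root}\label{root}

Let the quark sources belong to the first replica. Let $\mathcal D$ be the operator in the quark bilinear part of (\ref{bare}) for one replica, including the masses and $\Theta$. Integration over the quarks gives
\[
(\det\mathcal D)^{n_r}\exp\big(\langle\iota\bar\zeta,\mathcal D^{-1}\iota\zeta\rangle/\hbar\big).
\]
The perturbation series of this expression is defined for all $n_r\in\mathbb C$: each closed quark loop receives a factor $n_r$. The rooted staggered theory is the case $n_r=\frac14$. We reach it by the replica argument of \cite{BG,Sha}, whose hypothesis is now established.

\begin{theorem}\label{T4}
The constants $z^{(l)}$ of Theorem \ref{T1} are polynomials in $n_r$ of degree at most $l$. With these polynomials as counterterms, Theorem \ref{T3} holds for every $n_r\in\mathbb C$. So do the bounds on the constants and the vanishing statements in Theorem \ref{T1} A).

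In particular, let the sources $\Theta$ be trivial in taste and let the quark sources belong to one fixed taste. Let $W^{a,\rm root}_l$ belong to staggered QCD with the fourth root of each of the $N_f$ determinants. Let $W^{a,\rm Wilson}_l$ belong to ordinary Wilson QCD with $N_f$ quarks, renormalized by (\ref{rc}). Then both have the same continuum limit $W^0_l$, and
\[
|W_l^{a,\rm root}(t)-W_l^0(t)|\le a^2\,\cP(\log\tfrac1a),\qquad|W_l^{a,\rm Wilson}(t)-W_l^0(t)|\le a\,\cP(\log\tfrac1a).
\]
\end{theorem}

\begin{proof}
Every vertex is at most bilinear in the quarks. Closed quark loops are therefore disjoint, and a graph with $h$ loops has at most $h$ of them. If it contributes at order $\hbar^l$, its vertices have total order $l-h$. Suppose that $z^{(l')}$ has degree at most $l'$ for $l'<l$. Then $\cN\tilde L_l^{a,1}$ is a polynomial in $n_r$ of degree at most $h+(l-h)=l$. By (\ref{ct}) the same is true of $z^{(l)}$, and then of $W_l^{a,\Lambda}(t)$.

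Lagrange interpolation gives
\[
W_l^{a,\Lambda}(t;n_r)=\sum_{r=1}^{l+1}W_l^{a,\Lambda}(t;r)\prod_{\substack{1\le r'\le l+1\\ r'\ne r}}\frac{n_r-r'}{r-r'},
\]
and likewise for $z^{(l)}$. The weights do not depend on $a$, $\Lambda$, $t$ or the regularization. The first part of the theorem thus follows from Theorems \ref{T1} and \ref{T3} for $r=1,\dots,l+1$.

For Wilson quarks $Z_\Theta$ commutes with (\ref{taste}), so it maps taste singlets to taste singlets. For such sources $\mathcal D=\mathcal D_1\otimes1$, where $\mathcal D_1$ is the Wilson operator for $N_f$ quarks without taste index. In each closed loop the taste trace gives a factor $4$, which cancels $n_r=\frac14$. An open quark line keeps its taste. The four-taste Wilson theory at $n_r=\frac14$ is therefore, graph by graph, ordinary Wilson QCD with $N_f$ quarks. The two bounds are (\ref{Wb}) with $\kappa=2$ and $\kappa=1$.
\end{proof}

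\section*{Concluding remarks}

We have shown that staggered quarks, with or without the fourth root, regularize QCD to all orders of perturbation theory. The proof uses few special properties of the action. The shifts (\ref{shift}) make the relevant quark terms taste singlets. The chiral symmetry (\ref{flip}) removes the additive mass renormalization and all terms of dimension five. The taste-changing four-quark interactions enter only through the boundary values (\ref{init}), and their dimension makes them disappear at the rate $a^2$.

Our constants are not uniform in the loop order. The results therefore do not decide whether the fourth root is valid nonperturbatively. They supply the perturbative premise of the arguments in \cite{Sha,Shamir}, whose further assumptions remain open.

Theorems \ref{T1} and \ref{T2} include vanishing quark masses, whereas we removed the infrared cutoff only for $m_f>0$. For massless quarks one would have to keep their infrared dimension equal to $3/2$ and control the quark mass term in Lemma \ref{LIR}. It would also be of interest to treat Ginsparg--Wilson chiral gauge theories in this way, since the lattice action enters our estimates only through its symmetries, its free propagators and the boundary values at $\Lambda_0$.

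\end{document}
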